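\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\G}{\mathcal G}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\jd}{\langle d\rangle}
\newcommand{\wM}{\widetilde M}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}
\title[Polyharmonic operator on arbitrary manifolds]{Determining the first order perturbation of a polyharmonic operator on an arbitrary manifold from local data}
\author{Claude}
\date{Autonomous unpublished manuscript}

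\begin{abstract}
We show that a bounded vector field $X$ and a bounded potential $q$ in the operator $(-\Delta_g)^m+X+q$, $m\ge2$, are determined by the Cauchy data on any nonempty open part of the boundary. The manifold is any given compact connected Riemannian manifold of dimension at least two. The result follows from uniqueness up to gauge for second order systems with bounded coefficients. The main tool is an estimate of H\"ormander type for a pair of Laplacians on the product of a negatively curved ball with itself.
\end{abstract}

\maketitle

\section{Introduction}
Let $(M,g)$ be a compact connected smooth Riemannian manifold of dimension $n\ge2$ with nonempty boundary and outer unit normal $\nu$. For an integer $m\ge1$, a complex vector field $X\in L^\infty(M,TM)$ and a complex function $q\in L^\infty(M)$, put
$$
\mathcal L_{g,X,q}=(-\Delta_g)^m+X+q .
$$
A function $u\in H^{2m}(M)$ has the traces
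$$
\gamma u=(\Delta_g^ku|_{\p M})_{k=0}^{m-1},\qquad \widetilde\gamma u=(\p_\nu\Delta_g^ku|_{\p M})_{k=0}^{m-1}.
$$
Fix a nonempty open set $\Gamma\subset\p M$. The Cauchy data on $\Gamma$ form the set
$$
C^\Gamma_{g,X,q}=\{(\gamma u,\widetilde\gamma u|_\Gamma):u\in H^{2m}(M),\ \mathcal L_{g,X,q}u=0,\ \supp\gamma u\subset\Gamma\}.
$$
If $\Gamma=\p M$ and the problem with $\gamma u$ prescribed is uniquely solvable, this is the graph of the Dirichlet-to-Neumann map. We ask whether $C^\Gamma_{g,X,q}$ determines $X$ and $q$.

For $m=1$ this is possible only up to gauge, since conjugation by a nonvanishing function which equals $1$ to first order on $\Gamma$ preserves the data. Krupchyk, Lassas and Uhlmann \cite{KLU} found that the ambiguity disappears for $m\ge2$ in domains of $\R^n$, $n\ge3$. Assylbekov and Yang \cite{AY} carried this over to the admissible manifolds of \cite{DKSU}, which embed conformally in the product of a line and a simple manifold. Their main theorem takes $\Gamma=\p M$, $q\in L^\infty$, and $X\in W^{1,\infty}$ vanishing on $\p M$. For $m=2$ and continuous coefficients, Yan \cite{Y} replaced simplicity by injectivity of the geodesic ray transform of the transversal manifold. The partial data results \cite{BK,KLU2} concern Euclidean domains and restrict the unmeasured part of the boundary. For planar domains see \cite{BKP}. All these works use complex geometric optics solutions, whose construction restricts the geometry when $n\ge3$.

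For second order equations with smooth coefficients and $n\ge3$, such restrictions were lifted in 2026. The preprints \cite{OA1,OA2} of OpenAI recover a metric, and a metric together with a unitary connection of rank two, from one boundary patch. Chen, Jiang, Liu and Tao \cite{CJLT} recover a smooth real potential in $-\Delta_g+q$ on any given manifold.
\medskip

Our main theorem has no hypothesis on the geometry, on $\Gamma$, or on the spectrum.

\begin{Theorem}\label{main}
Let $m\ge2$, $X_1,X_2\in L^\infty(M,TM)$ and $q_1,q_2\in L^\infty(M)$. If $C^\Gamma_{g,X_1,q_1}=C^\Gamma_{g,X_2,q_2}$ for some nonempty open set $\Gamma\subset\p M$, then $X_1=X_2$ and $q_1=q_2$.
\end{Theorem}

We deduce it from a result of second order. By a \emph{system} we mean an operator
$$
L=-\Delta_g+B\cdot\nabla+Q
$$
on $\C^N$-valued functions, where $B$ is an $N\times N$ matrix of $L^\infty$ vector fields and $Q$ is an $N\times N$ matrix of $L^\infty$ functions. Let $C^\Gamma_L$ be the set of pairs $(u|_{\p M},\p_\nu u|_\Gamma)$ with $u\in H^2(M)$, $Lu=0$ and $\supp(u|_{\p M})\subset\Gamma$. A \emph{gauge} on an open set is a $C^1$ map $G$ into $GL_N(\C)$ with $\Delta_gG\in L^\infty_{\rm loc}$. The relation $L_1G=GL_2$ is equivalent to
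\begin{equation}\label{gauge}
2\nabla G=B_1G-GB_2,\qquad \Delta_gG=B_1\cdot\nabla G+Q_1G-GQ_2 .
\end{equation}

\begin{Theorem}\label{systems}
If two systems satisfy $C^\Gamma_{L_1}=C^\Gamma_{L_2}$, then $L_1G=GL_2$ for a gauge $G$ on $M^{\rm int}$. This gauge is Lipschitz on $M$ and $C^1$ up to $\Gamma$, and $G=I$, $\p_\nu G=0$ on $\Gamma$.
\end{Theorem}

The case $N=1$ settles the problem for $m=1$. In particular, $C^\Gamma_{g,0,q}$ determines $q\in L^\infty(M)$. Another consequence is the density of products of solutions, which was known for Euclidean harmonic functions \cite{DKSjU} and for analytic backgrounds \cite{BLU}.

\begin{Theorem}\label{density}
Let $q\in L^\infty(M)$, and suppose that $0$ is not a Dirichlet eigenvalue of $-\Delta_g+q$. Then the products of pairs of $H^2$ solutions of $(-\Delta_g+q)u=0$ with boundary values supported in $\Gamma$ span a dense subspace of $L^1(M)$.
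\end{Theorem}

Unlike \cite{OA1,OA2}, we assume that the metric is known. We also do not treat the distributional coefficients or the general tensorial perturbations which have been studied in $\R^n$, for example in \cite{AI,BK}.

The outline of our proof is that of \cite{OA1,OA2}. One attaches a cap to $\Gamma$ and enlarges the known region across a touching ball, using functions of two points which solve one equation in each variable and a radius which shrinks near the point of contact. The identification of fibres by source solutions comes from \cite{LLS,OA2}. We use no result of these papers. Their continuation of a Green kernel to small spheres, and their angular estimate there, are replaced by Proposition~\ref{carleman}, which tolerates bounded coefficients and produces solutions that can be inserted in an integral identity. It is modelled on H\"ormander's method for $\bar\p$ \cite{H}. Negative curvature supplies the positivity, as it does in the Carleman estimates of \cite{PS}. We also borrow the quantitative Runge argument of \cite{RS}, the use of an inversion from \cite{DKSjU}, and the reduction to a system from \cite{AY,KLU}.

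Section~\ref{sec:carleman} contains the estimate, and Section~\ref{sec:solutions} the solutions built from it. Theorem~\ref{systems} is proved in Section~\ref{sec:proof}, apart from a localization result which is the subject of Section~\ref{sec:runge}. Theorems~\ref{main} and \ref{density} are derived in Section~\ref{sec:last}.

We write $\langle u,v\rangle=\int u\cdot v\,d\mathrm{Vol}$ for the bilinear pairing and $L^tu=-\Delta_gu-\div(B^tu)+Q^tu$ for the transpose. Solutions are weak solutions in $H^1_{\rm loc}$. By interior regularity, for every $p<\infty$ the solutions of $Lu=0$ lie in $W^{2,p}_{\rm loc}$ and those of $L^tu=0$ lie in $W^{1,p}_{\rm loc}$.

\section{A Carleman estimate for a pair of Laplacians}\label{sec:carleman}
Let $\B\subset\R^n$ be the open unit ball. In this section and the next, $g$ is a smooth metric on $\overline\B$ within $\delta$ of the Euclidean metric in $C^3$, where $\delta>0$ is small in terms of $n$ and $N$ only. Fix $t_0\in(0,1/4)$. Let $\vartheta(t)=e^{-2/(t-t_0)}$ for $t>t_0$ and $\vartheta(t)=0$ otherwise; this function is convex on $[0,1]$. Set
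$$
r(x)=\lambda^{-1/3}(1-|x|^2)^{60}e^{-\lambda\vartheta(|x|^2)},\qquad h=r^{-2}g,\qquad \eps=\lambda^{-1/12}.
$$
Thus $r^{1/4}\le\eps$. The parameter $\lambda$ is large in terms of $t_0$ and $\delta$. The constants in $\lesssim$ and $O(\cdot)$ depend only on $n$ and $N$.

\begin{Lemma}\label{metric}
The metric $h$ is complete. With respect to $h$,
$$
\sec\le-r^2,\qquad |\Rm|\le r^{7/4},\qquad |\nabla\Rm|\le r^{11/4},\qquad |\nabla\log r|\le r^{1/2},
$$
and $\int r\,ds\le6$ along every geodesic segment. The vector field $\xi=r^2x^i\p_i$ satisfies $|\xi|\le2r$ and $\div\xi\ge r^2$.
\end{Lemma}
\begin{proof}
Completeness follows from $r\le(1-|x|^2)^{60}$. In the rest of this proof derivatives refer to $g$. Write $\varrho=|x|^2$ and $\Lambda=-\log r=F(\varrho)$. Then $F'\ge60$, $F''\ge0$, $\nabla^2\varrho\ge g$ and $|\nabla\varrho|\le3$. For $1\le j\le3$ we have $|\vartheta^{(j)}|\le C\vartheta^{59/60}$, so $\lambda|\vartheta^{(j)}|\le C(\lambda^{1/3}e^{\lambda\vartheta})^{1/20}$. Hence $|\nabla^j\Lambda|\le Cr^{-1/20}$. The formulas for a conformal change bound the $h$-norms of $\Rm_h$, its covariant derivative, and $d\Lambda$ by $Cr^{19/10}$, $Cr^{57/20}$ and $Cr^{19/20}$. The constants are absorbed because $r\le\lambda^{-1/3}$. On a plane $\pi$,
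$$
\sec_h(\pi)=r^2\big(\sec_g(\pi)-\tr_\pi\nabla^2\Lambda-|(\nabla\Lambda)^{\perp\pi}|^2\big)\le-r^2 .
$$
An $h$-geodesic with $g$-unit tangent $T$ satisfies $\nabla_TT=(\nabla\Lambda)^{\perp T}$. Along it,
$\varrho''=\nabla^2\varrho(T,T)+F'|(\nabla\varrho)^{\perp T}|^2\ge1$ and $|\varrho'|\le3$. So its $g$-length, which is $\int r\,ds$, is at most $6$. Finally, $\div_h\xi=r^2(\div_g(x^i\p_i)+(n-2)x^i\p_i\Lambda)\ge r^2$.
\end{proof}

Thus $(\B,h)$ is a Cartan--Hadamard manifold. For the rest of this section we use the metric $h\oplus h$ on $\B\times\B$, with the $L^2$ product $(\cdot,\cdot)$ and norm $\|\cdot\|$. The subscripts $1,2$ on $\nabla,\Delta,\div$ refer to the variables $x,y$. Let $d=d(x,y)$ be the distance and $\jd=(1+d^2)^{1/2}$. Let $\bar r(x,y)$ be the maximum of $r$ on the geodesic from $x$ to $y$, and let $\Pi:T_y\B\to T_x\B$ be parallel transport along it. The sign $\perp$ denotes components normal to this geodesic. Put
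$$
\Phi=\tfrac12d^2,\qquad e_j=\Delta_j\Phi-n,\qquad \mu=\min(\bar r^2\jd^2,\bar r),\qquad \mu_0=\min(\bar r^2d^2,\bar r).
$$
In nonpositive curvature the points of a geodesic segment move no faster than its endpoints, so $|\nabla\log\bar r|\le1$. Therefore
\begin{equation}\label{mu}
|\nabla\mu|\lesssim\mu,\qquad \bar r^2\le\mu\le\eps,\qquad 0\le\mu-\mu_0\le\mu\jd^{-2},\qquad \bar r\le e^dr(x).
\end{equation}

\begin{Lemma}\label{jacobi}
We have $|\nabla^2\Phi|\lesssim\jd$, $0\le e_j\lesssim\eps\mu^{1/2}d$, and
\begin{equation}\label{third}
|\nabla\Pi|\lesssim\eps\mu^{1/2},\qquad |\nabla e_j|\lesssim\eps\mu^{1/2}\jd,\qquad |\nabla(e_1-e_2)|\lesssim\eps\mu\jd .
\end{equation}
For $\Xi=(a,b)\in T_x\B\times T_y\B$,
\begin{equation}\label{hess}
\nabla^2\Phi(\Xi,\Xi)\ge(1-\eps)|a-\Pi b|^2+\tfrac1{32}\mu_0|a^\perp|^2 .
\end{equation}
\end{Lemma}
\begin{proof}
Let $c:[0,1]\to\B$ be the geodesic from $x$ to $y$, and put $\kappa=\int_c|\Rm|\,ds$ and $\kappa_1=\int_c|\nabla\Rm|\,ds$. By Lemma~\ref{metric},
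\begin{equation}\label{kappa}
\kappa\le\min(d\bar r^{7/4},6\bar r^{3/4})\le6\eps\mu^{1/2},\qquad
\kappa_1\le\min(d\bar r^{11/4},6\bar r^{7/4})\le6\eps\mu .
\end{equation}
Write fields along $c$ in a parallel orthonormal frame $(\mathbf e_i)$, and let $\mathsf R(t)$ be the matrix of $\Rm(\cdot,\dot c)\dot c$. Let $J$ be the Jacobi field with end values $a,b$, where $|a|,|b|\le1$. Since $|J|$ is convex, $|J|\le1$, and the Jacobi equation gives
\begin{equation}\label{J}
\dot J=b-a+O(d\kappa),\qquad J=(1-t)a+tb+O(d\kappa).
\end{equation}
The second variation formula reads
\begin{equation}\label{index}
\nabla^2\Phi(\Xi,\Xi)=\int_0^1\big(|\dot J|^2-\mathsf RJ\cdot J\big)\,dt=\dot J(1)\cdot b-\dot J(0)\cdot a .
\end{equation}
The bounds on $\nabla^2\Phi$ and $e_j$ follow.

Now move $(x,y)$ in the direction $(a,b)$ with a parameter $\sigma$. Keep the frame parallel in $t$, and parallel in $\sigma$ at $t=0$. From $\nabla_t\nabla_\sigma\mathbf e_i=\Rm(\dot c,J)\mathbf e_i$ we get $|\nabla_\sigma\mathbf e_i|\lesssim\kappa$, which proves the bound on $\nabla\Pi$. By \eqref{J},
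$$
\p_\sigma\mathsf R=\mathsf T+O\big(d^2|\nabla\Rm|+d^2\kappa|\Rm|\big),
$$
where $\mathsf T(t)$ is the matrix of $\Rm(\cdot,b-a)\dot c+\Rm(\cdot,\dot c)(b-a)$. Here $\int_0^1|\mathsf T|\,dt\lesssim\kappa$ and $|\mathsf T(t)-\mathsf T(0)|\lesssim d\kappa_1$. Jacobi fields minimize the integral in \eqref{index} for their end values. Therefore
$$
\p_\sigma e_1=-\sum_i\int_0^1(\p_\sigma\mathsf R)J_i\cdot J_i\,dt,
$$
where $J_i$ is the Jacobi field with end values $\mathbf e_i,0$. The same formula holds for $e_2$ with end values $0,\mathbf e_i$. Apply \eqref{J} to these fields. Since $\int_0^1(1-t)^2dt=\int_0^1t^2dt=\frac13$, we find for both values of $j$ that
$$
\p_\sigma e_j=-\tfrac13\tr\mathsf T(0)+O(d\kappa_1+d\kappa^2).
$$
As $|\mathsf T(0)|\lesssim\kappa+d\kappa_1$, the bounds \eqref{third} follow from \eqref{kappa}.

Finally, $r\ge\bar r/2$ on a subinterval of $[0,1]$ of length $\frac12\min(1,\bar r^{-1/2}d^{-1})$, because $|\nabla\log r|\le\bar r^{1/2}$ on $c$. Hence
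$$
-\int_0^1\mathsf RJ\cdot J\,dt\ge d^2\int_0^1r^2|J^\perp|^2dt\ge\frac{\mu_0}8\min|J^\perp|^2\ge\frac{\mu_0}{16}|a^\perp|^2-\frac{\mu_0}8\int_0^1|\dot J|^2dt .
$$
Together with $\int_0^1|\dot J|^2dt\ge|a-\Pi b|^2$ this gives \eqref{hess}.
\end{proof}

Let $Y_j$ be the vector field $\nabla_j\Phi$. Since $|Y_j|=d$, the conjugated Laplacians are
$$
P_j=e^{-\Phi}\Delta_je^\Phi=S_j+A_j,\qquad S_j=\Delta_j+d^2,\qquad A_j=2Y_j+\Delta_j\Phi .
$$
They commute with each other, $S_j$ is symmetric, and $A_j$ is antisymmetric. We write $\mathsf n(f)=|\nabla f|^2+\jd^2|f|^2$.

\begin{Proposition}\label{carleman}
For all $v_1,v_2\in C_0^\infty(\B\times\B)$,
$$
\int\mu\big(\mathsf n(v_1)+\mathsf n(v_2)\big)\lesssim\mathcal Q:=\|P_1^*v_1+P_2^*v_2\|^2+\|P_1v_2-P_2v_1\|^2 .
$$
\end{Proposition}
\begin{proof}
We may take $v_1,v_2$ real. Put $v_\pm=v_1\pm v_2$, $\nabla^\pm=\nabla_1\pm\Pi\nabla_2$, $P_-=P_1-P_2$, $A_-=A_1-A_2$, and
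$$
\mathcal N=\int\big(\mathsf n(v_+)+\mu\,\mathsf n(v_-)+|\nabla^+v_-|^2\big).
$$
It suffices to prove $\mathcal N\lesssim\mathcal Q+\eps\mathcal N$.

If a tensor field $T$ pairs $T_x\B$ with $T_y\B$, let
$$
\omega_T(f,f')=\int\big(T(\nabla_1f,\nabla_2f')-T(\nabla_1f',\nabla_2f)\big).
$$
This form is antisymmetric. When the derivatives are moved off $f$, the second derivatives of $f'$ cancel. So
\begin{equation}\label{omega}
|\omega_T(f,f')|\le\int(|\div_1T|+|\div_2T|)\,|f|\,|\nabla f'| .
\end{equation}

\emph{Step 1: the commutators.} Expanding the squares and using $[P_j,P_k]=0$ and $P_k^*=P_k-2A_k$, we get
\begin{equation}\label{expand}
\mathcal Q=\sum_{j,k}\|P_jv_k\|^2-2\sum_{j,k}([S_j,A_k]v_k,v_j)-2\sum_{j,k}([A_j,A_k]v_k,v_j).
\end{equation}
For every geodesic $c$, the fields $Y_1,Y_2$ are tangent to $c\times c$. In arc length coordinates there they equal $(s_1-s_2)\p_{s_1}$ and $(s_2-s_1)\p_{s_2}$. Hence $[Y_1,Y_2]=Y_2-Y_1$, and so $[A_1,A_2]=-2A_-$. The last term of \eqref{expand} is therefore $8(A_-v_2,v_1)=-4(A_-v_-,v_+)$.

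Integration by parts and $Y_k(d^2)=2d^2$ give
\begin{align*}
-([S_j,A_k]v_k,v_j)=\int\big(&2\nabla^2\Phi(\nabla_jv_j,\nabla_kv_k)+2\nabla^2\Phi(\nabla_jv_k,\nabla_kv_j)\\
&+\nabla_je_k\cdot\nabla_j(v_jv_k)+4d^2v_jv_k\big).
\end{align*}
With $\Xi=(\nabla_1v_1,\nabla_2v_2)$ and $T=\nabla_1\nabla_2\Phi$, the middle term of \eqref{expand} thus equals
$$
8\int\nabla^2\Phi(\Xi,\Xi)+8\|dv_+\|^2+4\omega_T(v_+,v_-)+2\sum_{j,k}\int\nabla_je_k\cdot\nabla_j(v_jv_k),
$$
where $dv_+$ is the product of $d$ and $v_+$. We have $\div_1T=\nabla_2e_1$ and $\div_2T=\nabla_1e_2$, so $\omega_T(v_+,v_-)=O(\eps\mathcal N)$ by \eqref{third} and \eqref{omega}. In the last sum substitute $v_{1,2}=(v_+\pm v_-)/2$. The terms containing $v_+$ are $O(\eps\mathcal N)$ by the bound on $\nabla e_k$. The remaining terms involve $e_1,e_2$ only through $\nabla(e_1-e_2)$, and so they are $O(\eps\mathcal N)$ too.

Apply \eqref{hess}, noting that $\nabla_1v_1-\Pi\nabla_2v_2=\frac12(\nabla^-v_++\nabla^+v_-)$. We obtain
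\begin{equation}\label{step1}
\mathcal Q\ge\sum_{j,k}\|P_jv_k\|^2+2\|\nabla^+v_-\|^2+2\mathcal E+\frac14\int\mu_0|\nabla_1^\perp v_1|^2+\mathcal C-O(\eps\mathcal N),
\end{equation}
where
$$
\mathcal E=\|\nabla^-v_+\|^2+4\|dv_+\|^2,\qquad \mathcal C=4(\nabla^+v_-,\nabla^-v_+)-4(A_-v_-,v_+).
$$

\emph{Step 2: the cross term.} Since $\Pi Y_2=-Y_1$, we have $(Y_1\pm Y_2)f=Y_1\cdot\nabla^\mp f$. Hence
$$
2n\|v_+\|^2\le\int(\Delta_1\Phi+\Delta_2\Phi)v_+^2=-2\int v_+Y_1\cdot\nabla^-v_+\le\tfrac12\mathcal E,
$$
and $8\|v_+\|^2\le\mathcal E$ because $n\ge2$. We express $\mathcal C$ in two ways. First,
$$
(\nabla^+v_-,\nabla^-v_+)=-((\Delta_1-\Delta_2)v_-,v_+)+\omega_\Pi(v_+,v_-).
$$
By \eqref{third} and \eqref{omega} this gives $\mathcal C=-4(P_-v_-,v_+)+O(\eps\mathcal N)$. Second, $A_-v_-=2Y_1\cdot\nabla^+v_-+(e_1-e_2)v_-$. This gives
$$
\mathcal C=4(\nabla^+v_-,\nabla^-v_+-2v_+Y_1)+O(\eps\mathcal N),\qquad \|\nabla^-v_+-2v_+Y_1\|^2\le2\mathcal E .
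$$
Taking two thirds of the first expression and one third of the second, we find
\begin{align*}
|\mathcal C|&\le\tfrac{2\sqrt2}3\|P_-v_-\|\mathcal E^{1/2}+\tfrac{4\sqrt2}3\|\nabla^+v_-\|\mathcal E^{1/2}+O(\eps\mathcal N)\\
&\le\tfrac15\|P_-v_-\|^2+\tfrac43\|\nabla^+v_-\|^2+\tfrac{16}9\mathcal E+O(\eps\mathcal N).
\end{align*}
Since $\|P_-v_-\|^2\le4\sum\|P_jv_k\|^2$, it follows from \eqref{step1} that
\begin{equation}\label{step2}
\mathcal M:=\sum_{j,k}\|P_jv_k\|^2+\|\nabla^+v_-\|^2+\|\jd v_+\|^2+\int\mu_0|\nabla_1^\perp v_1|^2\lesssim\mathcal Q+\eps\mathcal N .
\end{equation}

\emph{Step 3: $\mathcal N\lesssim\mathcal M$.} Let $f$ be one of $v_1,v_\pm$, and let $w$ be one of the weights $1,\mu,\mu\jd^{-1}$. Then $|\nabla w|\lesssim w\le1$, and
$$
(P_jf,wf)=\int\big(wd^2f^2-w|\nabla_jf|^2-f\nabla_jw\cdot\nabla_jf-(Y_jw)f^2\big).
$$
Consequently
\begin{equation}\label{energy}
\int w\,\mathsf n(f)\lesssim\mathcal M+\int w\jd^2f^2 .
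\end{equation}
As $v_-=2v_1-v_+$, it remains to bound $\int\mu\jd^2v_1^2$.

Take $f=v_1$ and $\mathsf Y=\mu\jd^{-2}Y_1$. We have $|\mathsf Y|+|\nabla\mathsf Y|\lesssim\mu\jd^{-1}$. Integration by parts gives
$$
(P_1f,\mu f+\mathsf Yf)=\int\mu\big(d^2f^2-|\nabla_1f|^2+2\jd^{-2}(Y_1f)^2\big)+O\Big(\int\mu\jd^{-1}\mathsf n(f)\Big).
$$
Moreover $|\nabla_1f|^2\le|\nabla_1^\perp f|^2+\jd^{-2}(Y_1f)^2+\jd^{-2}|\nabla f|^2$. By \eqref{mu} and \eqref{energy},
$$
\int\mu\jd^2v_1^2\lesssim\mathcal M+\int\mu\jd^{-1}\mathsf n(v_1)\lesssim\mathcal M+\int\mu\jd v_1^2 .
$$
For a large $d_0=d_0(n)$, the part of the last integral over $\{d>d_0\}$ is absorbed on the left. On $\{d\le d_0+1\}$ we have $\mu\lesssim r(x)^2$. So it is enough to bound $\|r(x)\chi v_-\|$, where $\chi=\chi(d)$ equals $1$ for $d\le d_0$ and vanishes for $d\ge d_0+1$.

The vector field $\Theta=(\xi(x),\Pi^{-1}\xi(x))$ acts by $\Theta f=\xi\cdot\nabla^+f$, so $\Theta\chi=0$. On $\supp\chi$, Lemma~\ref{metric} and \eqref{third} give $\div\Theta\ge(1-O(\eps))r(x)^2$. Hence
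$$
\tfrac12\|r(x)\chi v_-\|^2\le\int(\div\Theta)\chi^2v_-^2=-2\int\chi^2v_-\Theta v_-\le4\|r(x)\chi v_-\|\,\|\nabla^+v_-\| .
$$
Thus $\mathcal N\lesssim\mathcal M$, and \eqref{step2} completes the proof.
\end{proof}

\section{Solutions in two variables}\label{sec:solutions}
In this section $L_1,L_2$ are systems on $(\B,g)$ with $|B_j|+|Q_j|\le\delta$. The Dirichlet problems for them and for their transposes are coercive. Let $\mathcal V$ be the space of solutions of $L_2u=0$ in $\B$ whose boundary values are those of an affine map $\ell:\R^n\to\C^N$. The $W^{2,p}$ estimate gives $\|u-\ell\|_{C^1(\overline\B)}\lesssim\delta\|\ell\|_{C^1(\overline\B)}$. Hence
\begin{equation}\label{jets}
\mathcal V\ni u\mapsto(u(x),\nabla u(x))\quad\text{is bijective for every }x\in\B .
\end{equation}

We consider functions on $\B\times\B$ with values in $\C^N\otimes\C^N$. The operator $L_1^t$ acts in $x$ on the first factor, and $L_2$ acts in $y$ on the second. These actions commute.

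By the covariance of the conformal Laplacian and Lemma~\ref{metric},
\begin{equation}\label{conf}
\widetilde L_j:=r^{\frac{n+2}2}L_jr^{-\frac{n-2}2}=-\Delta_h+\widetilde B_j\cdot\nabla+\widetilde Q_j,\qquad |\widetilde B_j|_h+|\widetilde Q_j|\lesssim\delta r .
\end{equation}
The transpose of $\widetilde L_1$ for the volume of $h$ is $r^{\frac{n+2}2}L_1^tr^{-\frac{n-2}2}$. Put
$$
\mathcal P_1=-e^{-\Phi}\widetilde L^t_{1,x}e^\Phi,\qquad \mathcal P_2=-e^{-\Phi}\widetilde L_{2,y}e^\Phi .
$$
In the metric $h\oplus h$, let $\mathcal X$ be the completion of $C_0^\infty$ for $\|v\|_{\mathcal X}^2=\int\mu\,\mathsf n(v)$. Let $\mathcal Y$ be the space of $W\in H^1_{\rm loc}$ for which $\|W\|_{\mathcal Y}^2=\int\jd^{-2}\mathsf n(W)$ is finite.

\begin{Lemma}\label{solve}
Suppose that the coefficients of $L_1,L_2$ are smooth. If $F=(F_1,F_2)\in\mathcal X^*$ and $\mathcal P_1F_2=\mathcal P_2F_1$, then there is $W\in\mathcal Y$ with $\mathcal P_jW=F_j$ for $j=1,2$ and $\|W\|_{\mathcal Y}\lesssim\|F\|_{\mathcal X^*}$.
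\end{Lemma}
\begin{proof}
We use the cutoffs $\chi_k=\chi(k^{-2}(\Phi(x,0)+\Phi(0,y)))$, where $\chi\in C_0^\infty(\R)$ equals $1$ near $0$ and $0\le\chi\le1$. They satisfy $\jd|\nabla\chi_k|+|\Delta_j\chi_k|\lesssim1$.

By Proposition~\ref{carleman} and the Riesz theorem, every $F\in\mathcal X^*$ gives a pair $U=(W,Z)\in L^2$, depending linearly on $F$, such that $\|U\|\lesssim\|F\|_{\mathcal X^*}$ and
\begin{equation}\label{square}
P_1W-P_2^*Z=F_1,\qquad P_2W+P_1^*Z=F_2 .
\end{equation}
This system is elliptic, so $U\in H^1_{\rm loc}$. Let $\psi=\chi_k\jd^{-1}$. Test the first equation with $\psi^2(W-Z)$ and the second with $\psi^2(W+Z)$, add, and take real parts. The principal terms give $-\|\psi\nabla U\|^2$. The lower order terms of the equations are $O(\jd|\nabla U|+\jd^2|U|)$. Therefore
$$
\|\psi\nabla U\|^2\lesssim(\|U\|+\|F\|_{\mathcal X^*})(\|\psi\nabla U\|+\|U\|).
$$
Letting $k\to\infty$ we get $\|U\|_{\mathcal Y}\lesssim\|F\|_{\mathcal X^*}$.

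If $T$ is $\mathcal P_j-P_j$ or its adjoint, then \eqref{conf} and $\bar r^2\le\mu$ give
$$
|(TW,v)|\lesssim\delta\int\bar r\big(|\nabla W||v|+|W||\nabla v|+\jd|W||v|\big)\lesssim\delta\|W\|_{\mathcal Y}\|v\|_{\mathcal X}.
$$
For small $\delta$, a Neumann series therefore solves \eqref{square} with $\mathcal P_j$ in place of $P_j$, and with the same bound.

The compatibility condition now gives $(\mathcal P_1\mathcal P_1^*+\mathcal P_2\mathcal P_2^*)Z=0$. This equation is elliptic, so $Z$ is smooth. Pair it with $\chi_k^4Z$. We have $|[\mathcal P_j^*,\chi_k^4]Z|\lesssim\chi_k^2(\jd^{-1}|\nabla Z|+|Z|)$, with support in $\supp\nabla\chi_k$. Hence
$$
\sum_j\|\chi_k^2\mathcal P_j^*Z\|^2\lesssim\int_{\supp\nabla\chi_k}\jd^{-2}\mathsf n(Z)\to0 .
$$
So $\mathcal P_j^*Z=0$, and $\mathcal P_jW=F_j$.
\end{proof}

We return to bounded coefficients and to the metric $g$. Fix $t_1\in(t_0,1/4)$ with
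\begin{equation}\label{t1}
n\vartheta(t_1)>(n-2)\vartheta(1/4),
\end{equation}
and put $\B_0=\{|x|^2<t_0\}$ and $\mathcal A=\{t_1<|x|^2<1\}$.

\begin{Proposition}\label{small}
Let finitely many $u_i\in\mathcal V$ and $\phi_i\in L^2(\B,\C^N)$ be given, with $\supp\phi_i\Subset\mathcal A$ and $\sum\phi_i(x)\otimes u_i(x)=0$ for almost every $x$. For large $\lambda$ there is $R\in H^1_{\rm loc}(\B\times\B)$ with
$$
L^t_{1,x}R=\sum\phi_i(x)\otimes u_i(y),\qquad L_{2,y}R=0,
$$
such that, as $\lambda\to\infty$,
$$
\|R\|_{L^2(\B_0\times\B_0)}\to0,\qquad \int_{|x|<1/2}\big(|R|^2+|\nabla_yR|^2\big)(x,x)\,dx\to0 .
$$
\end{Proposition}
The restriction to the diagonal makes sense, since $R(x,\cdot)$ solves $L_2u=0$ and is $C^1$ for almost every $x$.
\begin{proof}
Constants $C$ below are independent of $\lambda$. With $R=(r(x)r(y))^{-\frac{n-2}2}e^\Phi W$, the equations become $\mathcal P_1W=F_1$ and $\mathcal P_2W=0$, where
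$$
F_1=-e^{-\Phi}r(x)^{\frac{n+2}2}r(y)^{\frac{n-2}2}\sum\phi_i(x)\otimes u_i(y).
$$
The sum vanishes on the diagonal, so it is at most $C|\phi(x)||x-y|\le C|\phi(x)|\bar rd$, where $|\phi|=\sum|\phi_i|$. By \eqref{mu},
$$
|F_1|\le Ce^{-d^2/2+Cd}\,r(x)^{n+1}|\phi(x)| .
$$
Balls of $(\B,h)$ have at most exponential volume growth, uniformly in $\lambda$. Also $\mu\ge r(x)^2$ and $d\mathrm{Vol}_h=r^{-n}d\mathrm{Vol}_g$. Thus
$$
\|F_1\|_{\mathcal X^*}^2\le C\int r^n|\phi|^2dx\le Ce^{-n\lambda\vartheta(t_1)} .
$$

For fixed $\lambda$, mollify the coefficients of $L_1,L_2$, and replace each $u_i$ by the solution of the mollified equation with the same boundary values. These solutions converge to $u_i$ in $C^1(\overline\B)$, so the corresponding pairs $(F_1,0)$ converge in $\mathcal X^*$. Each pair satisfies the compatibility condition of Lemma~\ref{solve}. A weak limit in $\mathcal Y$ of the resulting solutions solves the original equations and satisfies
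\begin{equation}\label{W}
\|W\|^2\le Ce^{-n\lambda\vartheta(t_1)}
\end{equation}
in the norm of Section~\ref{sec:carleman}.

On $\B_0\times\B_0$ we have $r\ge C^{-1}\lambda^{-1/3}$ and $\Phi\le C\lambda^{2/3}$. So \eqref{W} gives the first limit. For the second, the set $\{y:d(x,y)\le1\}$ contains the Euclidean ball of radius $r(x)/10$ about $x$, and $r$ is comparable to $r(x)$ on it. The interior estimate for $L_2$ on that ball gives
$$
\big(|R|^2+|\nabla_yR|^2\big)(x,x)\le Cr(x)^{-n-2}\int_{d\le1}|R|^2dy\le Cr(x)^{2-2n}\int|W|^2d\mathrm{Vol}_h(y).
$$
The integral over $|x|<1/2$ is therefore at most
$$
C\sup_{|x|<1/2}r^{2-n}\,\|W\|^2\le C\lambda^ne^{\lambda((n-2)\vartheta(1/4)-n\vartheta(t_1))},
$$
which tends to zero by \eqref{t1}.
\end{proof}

These solutions yield a gauge across the sphere $|x|=1/2$.

\begin{Proposition}\label{local}
Suppose that $V=L_1-L_2$ vanishes for $|x|>1/2$. Suppose also that there are an open set $\Sigma\Subset\{1/8<|x|<1/2\}$ and a matrix kernel $K\in L^2(\Sigma\times\Sigma)$ such that
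\begin{equation}\label{identity}
\int_{1/4<|x|<1/2}a\cdot Vu=\iint_{\Sigma\times\Sigma}a(x)\cdot K(x,y)u(y)
\end{equation}
whenever $L_1^ta=0$ and $L_2u=0$ in $\{1/8<|x|<3/4\}$. Then for some $t_1<1/4$ there is a gauge $G$ on $\{t_1<|x|^2<1\}$ with $L_1G=GL_2$ and $G=I$ for $|x|>1/2$.
\end{Proposition}
\begin{proof}
Choose $t_0\in(1/16,1/4)$ with $\Sigma\subset\B_0$, and then $t_1$ as in \eqref{t1}. Let $\mathcal J(a\otimes u)$ be the left side of \eqref{identity} minus the right side. The same formula defines $\mathcal J(W)$ for any $W\in H^1_{\rm loc}(\B\times\B)$ with $L_{2,y}W=0$: in the first term one applies $V$ in $y$, sets $y=x$ and contracts. Let $\B'=\{|x|<7/8\}$. By interior estimates, $|\mathcal J(W)|\le C\|W\|_{L^2(\B'\times\B')}$.

If in addition $L^t_{1,x}W=0$, then $\mathcal J(W)=0$. To see this, expand $W(x,\cdot)$ in an orthonormal basis of the space of $L^2(\B')$ solutions of $L_2u=0$. The coefficients solve $L_1^ta=0$, so \eqref{identity} applies to each term.

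For $u\in\mathcal V$ we have $\mathcal J(a\otimes u)=\langle a,f_u\rangle$, where $f_u\in L^2(\B)$ and $f_u=Vu$ in $\mathcal A$. Let $w_u\in H_0^1(\B)$ solve $L_1w_u=f_u$. Then $L_1(u-w_u)=0$ in $\mathcal A$. For $\phi\in L^2(\B)$ let $a_\phi\in H^1_0(\B)$ solve $L_1^ta_\phi=\phi$. Then
\begin{equation}\label{pair}
\mathcal J(a_\phi\otimes u)=\langle\phi,w_u\rangle .
\end{equation}
If $\phi$ is supported in $|x|>3/4$, the left side vanishes by \eqref{identity}. So $w_u=0$ there.

Let $\phi_i,u_i,R$ be as in Proposition~\ref{small}. The function $\sum a_{\phi_i}\otimes u_i-R$ solves both homogeneous equations, and $\mathcal J(R)\to0$ as $\lambda\to\infty$. By \eqref{pair},
\begin{equation}\label{order0}
\sum\langle\phi_i,w_{u_i}\rangle=0 .
\end{equation}
Let $\mathbf u$ be the matrix solution of $L_2\mathbf u=0$ with boundary value $I$; it is invertible on $\overline\B$. Denote its columns by $\mathbf u_k$, and let $\mathbf w$ have the columns $w_{\mathbf u_k}$. Given $u\in\mathcal V$ and $\phi\in C_0^\infty(\mathcal A)$, put $c=\mathbf u^{-1}u$. Apply \eqref{order0} to the pairs $(\phi,u)$ and $(-c_k\phi,\mathbf u_k)$, $1\le k\le N$. This gives $w_u=\mathbf w\mathbf u^{-1}u$ in $\mathcal A$. Thus
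$$
u-w_u=Gu\quad\text{in }\mathcal A,\qquad G=(\mathbf u-\mathbf w)\mathbf u^{-1}\in W^{2,p}_{\rm loc}(\mathcal A),\quad p<\infty .
$$
The first order operator $L_1G-GL_2$ annihilates $\mathcal V$, and so it is zero by \eqref{jets}. Hence \eqref{gauge} holds, and $\Delta_gG$ is locally bounded. The first equation in \eqref{gauge} gives $|\nabla\det G|\le C|\det G|$ in $\mathcal A$, and $|\nabla(G-I)|\le C|G-I|$ for $|x|>1/2$. Since $G=I$ for $|x|>3/4$, Gronwall's inequality shows that $G$ is invertible and equals $I$ for $|x|>1/2$.
\end{proof}

\section{Proof of Theorem~\ref{systems}}\label{sec:proof}
Systems and their transposes have the unique continuation property from open sets; this is recalled in Section~\ref{sec:runge}. We first pass to a larger manifold.

Take $0\le\beta\in C_0^\infty(\Gamma)$, small and not identically zero. Push $\p M$ outward by $\beta$ in a collar, and extend $g$ smoothly. This gives a compact connected manifold $\wM\supset M$ with smooth boundary, and a cap $E=\wM^{\rm int}\setminus M$. Call a system on $\wM$ \emph{invertible} if it maps $H_0^1(\wM)$ bijectively onto $H^{-1}(\wM)$.

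\begin{Proposition}\label{cap}
If $C^\Gamma_{L_1}=C^\Gamma_{L_2}$, then $L_1,L_2$ extend to invertible systems on $\wM$ which agree in $E$. Their inverses satisfy $\G_1\phi=\G_2\phi$ in $E$ for all $\phi\in L^2(E)$.
\end{Proposition}
\begin{proof}
Extend $B_j,Q_j$ by zero. Both operators are Fredholm of index zero. If $L_1$ is not invertible, take nonzero $u\in\ker L_1$ and $z\in\ker L_1^t$. They are continuous and vanish on no open set, so $\langle z,Qu\rangle\ne0$ for some matrix $Q\in C_0^\infty(E)$. The Lyapunov--Schmidt reduction of $L_1+tQ$ is a square matrix with entries $t\langle z_i,Qu_k\rangle+O(t^2)$, where $u_k$ and $z_i$ are bases of the two kernels. For small $t\ne0$ this matrix is nonzero, so the kernel has become smaller. After finitely many steps $L_1$ is invertible. We add the same terms to $L_2$.

Let $u_2\in H^1_0(\wM)$ solve $L_2u_2=\phi\in L^2(E)$. Then $u_2\in H^2(\wM)$, and its trace on $\p M$ is supported in $\supp\beta$. By hypothesis some $u\in H^2(M)$ with $L_1u=0$ has the same trace on $\p M$ and the same normal derivative on $\Gamma$. The function equal to $u$ in $M$ and to $u_2$ in $E$ lies in $H^2(\wM)\cap H^1_0(\wM)$, so it is $\G_1\phi$. For $\phi=0$ we get $u_2=0$ in $E$, and hence everywhere. Thus $L_2$ is invertible, and the last assertion follows.
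\end{proof}

Fix a ball $E_0\Subset E$. We write $D_s$ for concentric geodesic balls of radius $s$. The next result is proved in Section~\ref{sec:runge}.

\begin{Proposition}\label{localize}
Let $L_1,L_2$ be invertible systems on $\wM$, with inverses $\G_1,\G_2$.

\emph{(a)} At each point of $\wM^{\rm int}\setminus\overline{E_0}$, the values of $\G_j\phi$, $\phi\in L^2(E_0)$, fill $\C^N$.

\emph{(b)} Let $D_{5\rho}\Subset\wM^{\rm int}\setminus\overline{E_0}$ be a normal coordinate ball. Suppose that $V=L_1-L_2$ vanishes in $D_\rho$, and that $\G_1\phi=\G_2\phi$ in $D_\rho\cup E_0$ for all $\phi\in L^2(D_\rho\cup E_0)$. Then there are an open set $\Sigma\Subset D_{4\rho}\setminus\overline{D_\rho}$ and $K\in L^2(\Sigma\times\Sigma)$ such that
$$
\int_{D_{2\rho}\setminus D_\rho}u_1\cdot Vu_2=\iint_{\Sigma\times\Sigma}u_1(x)\cdot K(x,y)u_2(y)
$$
whenever $L_1^tu_1=0$ and $L_2u_2=0$ in $D_{4\rho}\setminus\overline{D_{2\rho/3}}$.
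\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{systems}]
Call a connected open set $U$ with $E_0\subset U\subset\wM^{\rm int}$ \emph{matched} if it carries a gauge $G$ with $L_1G=GL_2$ and $G=I$ in $E_0$. The component of $E$ containing $E_0$ is matched. On a matched set, unique continuation from $E_0$ gives
\begin{equation}\label{match}
\G_1\phi=G\G_2\phi\quad\text{in }U,\qquad\phi\in L^2(E_0).
\end{equation}
By Proposition~\ref{localize}(a) this determines $G$. So the union of all matched sets is matched, and from now on $U$ is this union.

For $\phi'\in L^2$ compactly supported in $U$, the function $z=\G_2^tG^t\phi'-G^t\G_1^t\phi'$ solves $L_2^tz=0$ in $U$. It vanishes in $E_0$ by \eqref{match}, and hence in $U$. Transposing, we obtain
\begin{equation}\label{match2}
\G_1G\phi=G\G_2\phi\quad\text{in }U,\qquad\phi\in L^2,\ \supp\phi\Subset U .
\end{equation}

Suppose that there is a point $p\in\p U\cap\wM^{\rm int}$. Then $p\notin\overline{E_0}$. Let $\mathbf u_j$ be the matrix with columns $\G_j\phi_1,\dots,\G_j\phi_N$, where $\phi_k\in L^2(E_0)$. By Proposition~\ref{localize}(a), each $\det\mathbf u_j(p)$ is a nonzero polynomial in $(\phi_k)$, so we can make both nonzero. Then $\mathbf u_1\mathbf u_2^{-1}$ is a gauge near $p$, and it agrees with $G$ on $U$ by \eqref{match}. Take a matrix logarithm which is holomorphic near its value at $p$, and a cutoff $\chi$ with small support which equals $1$ near $p$. Then
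$$
\widehat G=\exp\big(\chi\log(\mathbf u_1\mathbf u_2^{-1})\big)
$$
is a gauge on $\wM$. It equals $I$ in $E_0$ and near $\p\wM$, and equals $G$ at the points of $U$ near $p$. The operator $\widehat L_1=\widehat G^{-1}L_1\widehat G$ is an invertible system with inverse $\widehat G^{-1}\G_1\widehat G$.

Choose $p'\in U$ close to $p$, and let $D_\rho$ be the largest ball about $p'$ contained in $U$. Its boundary contains a point outside $U$, and $\rho\to0$ as $p'\to p$. By \eqref{match2} and density, Proposition~\ref{localize}(b) applies to $\widehat L_1,L_2$.

Let $\zeta$ be normal coordinates at $p'$, and set
$$
x=\frac{\rho\,\zeta}{2|\zeta|^2},\qquad\omega=\frac\rho{2|x|^2},\qquad g'=\omega^{-2}g .
$$
The radii $|\zeta|=\rho/2,\,2\rho/3,\,\rho,\,2\rho,\,4\rho$ become $|x|=1,\,3/4,\,1/2,\,1/4,\,1/8$. On $1/10\le|x|\le1$, the metric $g'$ tends to the Euclidean metric in $C^3$ as $\rho\to0$. As in \eqref{conf}, the operators $\omega^{\frac{n+2}2}L\,\omega^{-\frac{n-2}2}$, for $L=\widehat L_1$ and $L=L_2$, are systems for $g'$. Their lower order coefficients are $O(\rho)$. Keep $g'$ and these coefficients for $|x|\ge1/8$. Inside, interpolate $g'$ with the Euclidean metric by a fixed cutoff, and set the coefficients to zero. For $p'$ close to $p$ we are in the setting of Section~\ref{sec:solutions}.

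Solutions of the systems and of their transposes correspond under multiplication by $\omega^{\frac{n-2}2}$, and the integral of $u_1\cdot Vu_2$ is unchanged. So Proposition~\ref{localize}(b) gives \eqref{identity}. By Proposition~\ref{local}, there are $\rho'>\rho$ and a gauge $G'$ on $D_{\rho'}$ with $\widehat L_1G'=G'L_2$ and $G'=I$ in $D_\rho$.

The gauge $\widehat GG'$ intertwines $L_1$ and $L_2$ on $D_{\rho'}$. It satisfies \eqref{match} in $D_\rho$, and hence in $D_{\rho'}$ by unique continuation. It therefore agrees with $G$ on $U\cap D_{\rho'}$, by Proposition~\ref{localize}(a). So $U\cup D_{\rho'}$ is matched, which contradicts the maximality of $U$. We conclude that $U=\wM^{\rm int}$.

By \eqref{gauge} and Gronwall's inequality, $G$ is bounded and Lipschitz. Proposition~\ref{cap}, \eqref{match} and Proposition~\ref{localize}(a) give $G=I$ in all of $E$. Thus $G=I$ and $\p_\nu G=0$ on $\{\beta>0\}$. A solution of the first equation in \eqref{gauge} on $M$ is determined by its value at one point. So $G|_M$ is the same for all $\beta$ which are positive at a fixed point of $\Gamma$. The sets $\{\beta>0\}$ for such $\beta$ cover $\Gamma$, and the theorem follows.
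\end{proof}

\section{Runge approximation and localization}\label{sec:runge}
This section proves Proposition~\ref{localize}. We write $\|\cdot\|_S$ for the $L^2$ norm on $S$.

We use the classical Carleman estimate for the Laplacian, in the form which allows a divergence on the right; see \cite{IP}. On a closed annulus in normal coordinates $\zeta$, let $\varphi=e^{-\alpha|\zeta|}$ with $\alpha$ large. If $u\in H^1$ is supported in the annulus and $\Delta_gu=f_0+\div f$, then for large $\tau$
$$
\tau^3\|e^{\tau\varphi}u\|^2+\tau\|e^{\tau\varphi}\nabla u\|^2\le C\big(\|e^{\tau\varphi}f_0\|^2+\tau^2\|e^{\tau\varphi}f\|^2\big).
$$
This absorbs the lower order terms of a system or of its transpose. Let $u$ be a solution in $D_{2s}$, and let $s/2<s_0<s<s'<s_1<2s$. Cut $u$ off in the regions $s_0<|\zeta|<s$ and $s_1<|\zeta|<2s$. With Caccioppoli's inequality, we get
$$
\|u\|_{D_{s'}}\le Ce^{a\tau}\|u\|_{D_s}+Ce^{-b\tau}\|u\|_{D_{2s}},\qquad a=\varphi(s_0)-\varphi(s'),\quad b=\varphi(s')-\varphi(s_1).
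$$
Optimizing in $\tau$ gives
\begin{equation}\label{three}
\|u\|_{D_{s'}}\le C\|u\|_{D_s}^\theta\|u\|_{D_{2s}}^{1-\theta},\qquad\theta=\frac b{a+b}.
\end{equation}
The exponent $\theta$ is as close to $1$ as we wish if $s_0$ and $s'$ are close to $s$. Chains of balls give unique continuation. They also give, for solutions in a connected open set $\mathcal O\supset E_0$ and each compact $S\subset\mathcal O$, some $\theta'\in(0,1)$ with
\begin{equation}\label{prop}
\|u\|_S\le C\|u\|_{E_0}^{\theta'}\|u\|_{\mathcal O}^{1-\theta'} .
\end{equation}

\begin{Lemma}\label{runge}
Let $L$ be an invertible system on $\wM$ or the transpose of one, with inverse $\G$. Let $D_{3\rho}\Subset\wM^{\rm int}\setminus\overline{E_0}$ be a normal coordinate ball. There is $C$ with the following property. If $Lu=0$ in $D_{3\rho}$, $\|u\|_{D_{3\rho}}\le1$ and $k\ge0$, then some $\phi\in L^2(E_0)$ satisfies
$$
\|u-\G\phi\|_{D_{2\rho}}\le Ce^{-k},\qquad\|\phi\|_{E_0}\le Ce^{Ck}.
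$$
\end{Lemma}
\begin{proof}
Take $\chi\in C_0^\infty(D_{3\rho})$ equal to $1$ near $\overline{D_{2\rho}}$. For $f\in L^2(D_{2\rho})$ put $z=\G^tf$. Then $\langle f,u\rangle=\langle z,[L,\chi]u\rangle$, and $L^tz=0$ in the connected set $\wM^{\rm int}\setminus\overline{D_{2\rho}}$. By \eqref{prop} and Young's inequality,
$$
|\langle f,u\rangle|\le C\|z\|_{\supp\nabla\chi}\le Ce^{-k}\|f\|_{D_{2\rho}}+Ce^{Ck}\|\G^tf\|_{E_0}.
$$
Apply the Hahn--Banach theorem on the space of pairs $(f,\G^tf|_{E_0})$. It gives $u=u'+\G\phi$ in $D_{2\rho}$, with $\|u'\|_{D_{2\rho}}\le Ce^{-k}$ and $\|\phi\|_{E_0}\le Ce^{Ck}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{localize}]
For (a), rescaling and \eqref{jets} show that solutions in a small ball take every value at its centre. By Lemma~\ref{runge} and interior estimates, the values of $\G_j\phi$ there form a dense subspace of $\C^N$, which must be $\C^N$. We prove (b) in three steps.

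\emph{Step 1.} We claim that there is $\rho'\in(\rho,2\rho)$ with the following property. For each solution of $L_2u=0$ in $D_{3\rho}$ there is $w\in H^1_{\rm loc}(D_{\rho'})$ with
\begin{equation}\label{transfer}
L_1w=Vu\ \text{ in }D_{\rho'},\qquad w=0\ \text{ in }D_\rho,\qquad\|w\|_{D_{\rho'}}\le C\|u\|_{D_{3\rho}}.
\end{equation}
Let $\|u\|_{D_{3\rho}}=1$. Taking differences in Lemma~\ref{runge}, write $u=\sum_k\G_2\phi_k$ in $D_{2\rho}$, where $\|\G_2\phi_k\|_{D_{2\rho}}\le Ce^{-k}$ and $\|\phi_k\|_{E_0}\le Ce^{C_0k}$. The function $\G_1\phi_k$ solves the $L_1$ equation in $D_{2\rho}$ and equals $\G_2\phi_k$ in $D_\rho$. By \eqref{three},
$$
\|\G_1\phi_k\|_{D_{\rho'}}\le Ce^{-k(\theta-C_0(1-\theta))}.
$$
For $\rho'$ close to $\rho$ these norms are summable, and $w=u-\sum\G_1\phi_k$ satisfies \eqref{transfer}.

The hypothesis on $\G_1,\G_2$ is preserved by transposition. So, after decreasing $\rho'$, each solution of $L_1^tu=0$ in $D_{3\rho}$ gives in the same way a function $w'$ with $L_2^tw'=V^tu$ and the last two properties in \eqref{transfer}.

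\emph{Step 2.} Fix $\rho''\in(\rho,\rho')$, and put $\Sigma'=D_{7\rho/2}\setminus\overline{D_{\rho''}}$ and $|u|_*=\|u\|_{H^1(\Sigma')}$. For $u_1,u_2$ as in (b), we show that
\begin{equation}\label{bound}
\Big|\int_{D_{2\rho}\setminus D_\rho}u_1\cdot Vu_2\Big|\le C|u_1|_*|u_2|_* .
\end{equation}
Take $\chi\in C_0^\infty(D_{\rho'})$ equal to $1$ near $\overline{D_{\rho''}}$. It suffices to bound $\int\chi u_1\cdot Vu_2$.

Let $\chi_1\in C_0^\infty(D_{7\rho/2})$ equal $1$ near $\overline{D_{3\rho}}$. Let $\chi_0$ be smooth, vanish near $\overline{D_{2\rho/3}}$ and equal $1$ outside $D_{5\rho/6}$. Define
$$
u_2^{\rm in}=\G_2[L_2,\chi_1]u_2,\qquad u_2^{\rm out}=\G_2[L_2,\chi_0]u_2,
$$
and define $u_1^{\rm in},u_1^{\rm out}$ in the same way with $L_1^t,\G_1^t$. All these sources lie in $L^2$, and $\chi_0\chi_1u_j=u_j^{\rm in}+u_j^{\rm out}$. The function $u_j^{\rm in}$ solves its homogeneous equation in $D_{3\rho}$, and
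$$
\|u_j^{\rm in}\|_{H^1(\wM)}+\|u_j^{\rm out}\|_{H^1(\wM\setminus D_{\rho''})}\le C|u_j|_* .
$$
We split the integral into three terms. With $w$ associated to $u_2^{\rm in}$ by Step 1,
$$
\int\chi u_1\cdot Vu_2^{\rm in}=\langle\chi\chi_0u_1,L_1w\rangle=\langle[L_1^t,\chi]u_1,w\rangle .
$$
With $w'$ associated to $u_1^{\rm in}$,
$$
\int\chi u_1^{\rm in}\cdot Vu_2^{\rm out}=\langle w',[L_2,\chi]u_2^{\rm out}\rangle-\langle u_1^{\rm in},[V,\chi]u_2^{\rm out}\rangle .
$$
Finally, the sources of $u_1^{\rm out}$ and $u_2^{\rm out}$ are supported in $D_\rho$, and $\G_1V\G_2=\G_2-\G_1$. Hence $\langle u_1^{\rm out},Vu_2^{\rm out}\rangle=0$, and
$$
\int\chi u_1^{\rm out}\cdot Vu_2^{\rm out}=-\int_{\wM}(1-\chi)u_1^{\rm out}\cdot Vu_2^{\rm out}.
$$
Each of the three right sides is at most $C|u_1|_*|u_2|_*$ in absolute value. This proves \eqref{bound}.

\emph{Step 3.} Choose open sets $\Sigma'\Subset\Sigma''\Subset\Sigma\Subset D_{4\rho}\setminus\overline{D_\rho}$. By Caccioppoli's inequality, the form in \eqref{bound} is bounded by $C\|u_1\|_\Sigma\|u_2\|_{\Sigma''}$. Extend it to the closures of the two solution spaces in $L^2(\Sigma)$, and by zero on their orthogonal complements. If $(f_k)$ is an orthonormal basis of the second closure, the interior sup norm estimate gives $\sum|f_k(y)|^2\le C$ on $\Sigma''$. So $\sum\|f_k\|^2_{\Sigma''}<\infty$. The form is therefore Hilbert--Schmidt, and it has a kernel $K\in L^2(\Sigma\times\Sigma)$.
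\end{proof}

\section{Proofs of Theorems~\ref{main} and \ref{density}}\label{sec:last}
\begin{proof}[Proof of Theorem~\ref{main}]
The equation $\mathcal L_{g,X_j,q_j}u=0$ becomes a system $L_jU=0$ for $U=(u,-\Delta_gu,\dots,(-\Delta_g)^{m-1}u)$, namely
$$
-\Delta_gU_k-U_{k+1}=0\quad(k<m),\qquad-\Delta_gU_m+X_jU_1+q_jU_1=0 .
$$
We check that $C^\Gamma_{L_1}=C^\Gamma_{L_2}$. If $U\in H^2(M)$ solves $L_jU=0$ and has smooth boundary values, elliptic regularity gives successively $U_{m-1}\in H^4,\dots,U_1\in H^{2m}$. So the two sets have the same elements with Dirichlet part in $C_0^\infty(\Gamma)$.

The Dirichlet problem for $L_j$ is solvable, with a continuous solution operator, on a closed subspace of $H^{3/2}(\p M)$ of finite codimension. Its kernel is finite dimensional. Given an element of $C^\Gamma_{L_2}$, mollify its Dirichlet part and restore the solvability conditions by corrections from a fixed finite dimensional subspace of $C_0^\infty(\Gamma)$. This approximates the element, in $H^{3/2}(\p M)\times L^2(\Gamma)$, by elements with smooth Dirichlet part. These belong to $C^\Gamma_{L_1}$. So does their limit, since the Neumann data of the kernel of $L_1$ form a finite dimensional, hence closed, space. The opposite inclusion is symmetric.

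Let $G$ be the gauge from Theorem~\ref{systems}. Only the last rows of $B_1$ and $B_2$ are nonzero. For $k<m$, the first equation in \eqref{gauge} therefore reads
$$
2\nabla G_{kl}=-G_{km}(B_2)_{ml}.
$$
Take $l=m$. Since $G_{km}=0$ on $\Gamma$, we get $G_{km}=0$ in $M$. So the first $m-1$ rows of $G$ are constant, and equal those of $I$. As $m\ge2$, we may now take row $m-1$ of the second equation in \eqref{gauge}. It says that $0=-G_{ml}+\delta_{ml}$ for every $l$. Hence $G=I$ and $L_1=L_2$, that is, $X_1=X_2$ and $q_1=q_2$.
\end{proof}

\begin{Remark}{\rm
This argument allows arbitrary bounded entries in the last rows of $B_j$ and $Q_j$. So for $m\ge2$ the Cauchy data on $\Gamma$ determine all the $L^\infty$ vector fields $X^{(k)}$ and functions $q^{(k)}$ in
$$
(-\Delta_g)^m+\sum_{k=0}^{m-1}(X^{(k)}+q^{(k)})(-\Delta_g)^k .
$$
}\end{Remark}

\begin{proof}[Proof of Theorem~\ref{density}]
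Let $f\in L^\infty(M)$ annihilate the products, and put $L=-\Delta_g+q$. Consider the systems
$$
L_1=\begin{pmatrix}L&0\\f&L\end{pmatrix},\qquad L_2=\begin{pmatrix}L&0\\0&L\end{pmatrix}.
$$
If $(u_1,u_2)$ solves the second with boundary values supported in $\Gamma$, then the solution of the first with the same boundary values is $(u_1,u_2+w)$. Here $w\in H^2\cap H^1_0$ and $Lw=-fu_1$. For every solution of $Lu=0$ with boundary values in $C_0^\infty(\Gamma)$, Green's formula gives
$$
\int_{\p M}u\,\p_\nu w=\int_Mfu_1u=0 .
$$
So $\p_\nu w=0$ on $\Gamma$, and $C^\Gamma_{L_1}=C^\Gamma_{L_2}$. The gauge in Theorem~\ref{systems} is constant by \eqref{gauge}, and hence equals $I$. Thus $f=0$, and the Hahn--Banach theorem gives the density.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AI} Y. M. Assylbekov, K. Iyer, \emph{Determining rough first order perturbations of the polyharmonic operator}, Inverse Probl. Imaging {\bf 13} (2019), 1045--1066.

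\bibitem{AY} Y. M. Assylbekov, Y. Yang, \emph{Determining the first order perturbation of a polyharmonic operator on admissible manifolds}, J. Differential Equations {\bf 262} (2017); arXiv:1508.03706.

\bibitem{BKP} R. Bansal, V. P. Krishnan, R. R. Pattar, \emph{Determination of lower order perturbations of a polyharmonic operator in two dimensions}, arXiv:2309.06048.

\bibitem{BK} S. Bhattacharyya, P. Kumar, \emph{Local data inverse problem for the polyharmonic operator with anisotropic perturbations}, arXiv:2307.10608.

\bibitem{BLU} L. Busch, T. Liimatainen, G. Uhlmann, \emph{Density of products of solutions and the linearized Calder\'on problem in an analytic background}, arXiv:2610.19288.

\bibitem{CJLT} L. Chen, Y. Jiang, H. Liu, L. Tao, \emph{Determining Schr\"odinger potentials on Riemannian manifolds}, arXiv:2609.18711.

\bibitem{DKSU} D. Dos Santos Ferreira, C. Kenig, M. Salo, G. Uhlmann, \emph{Limiting Carleman weights and anisotropic inverse problems}, Invent. Math. {\bf 178} (2009), 119--171.

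\bibitem{DKSjU} D. Dos Santos Ferreira, C. Kenig, J. Sj\"ostrand, G. Uhlmann, \emph{On the linearized local Calder\'on problem}, Math. Res. Lett. {\bf 16} (2009), 955--970.

\bibitem{H} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. {\bf 113} (1965), 89--152.

\bibitem{IP} O. Yu. Imanuvilov, J.-P. Puel, \emph{Global Carleman estimates for weak solutions of elliptic nonhomogeneous Dirichlet problems}, Int. Math. Res. Not. (2003), no. 16, 883--913.

\bibitem{KLU} K. Krupchyk, M. Lassas, G. Uhlmann, \emph{Inverse boundary value problems for the perturbed polyharmonic operator}, Trans. Amer. Math. Soc. {\bf 366} (2014), 95--112.

\bibitem{KLU2} K. Krupchyk, M. Lassas, G. Uhlmann, \emph{Determining a first order perturbation of the biharmonic operator by partial boundary measurements}, J. Funct. Anal. {\bf 262} (2012), 1781--1801.

\bibitem{LLS} M. Lassas, T. Liimatainen, M. Salo, \emph{The Poisson embedding approach to the Calder\'on problem}, Math. Ann. {\bf 377} (2020), 19--67.

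\bibitem{OA1} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, 24 September 2026, github.com/openai/math.

\bibitem{OA2} OpenAI, \emph{Determination of a metric and a unitary connection from one boundary patch}, preprint, 5 October 2026, github.com/openai/math.

\bibitem{PS} G. P. Paternain, M. Salo, \emph{Carleman estimates for geodesic X-ray transforms}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 56} (2023).

\bibitem{RS} A. R\"uland, M. Salo, \emph{Quantitative Runge approximation and inverse problems}, Int. Math. Res. Not. (2019), no. 20, 6216--6234.

\bibitem{Y} L. Yan, \emph{Inverse boundary problems for biharmonic operators in transversally anisotropic geometries}, SIAM J. Math. Anal. {\bf 53} (2021); arXiv:2012.14273.

\end{thebibliography}
\end{document}
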